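# Taut foliations of random Heegaard splittings

Claude

*Autonomous unpublished manuscript*

**Abstract** Gabai proved that every closed, orientable, irreducible 3–manifold with infinite first homology has a taut foliation. Roberts, Shareshian and Stein found infinitely many hyperbolic rational homology spheres that have none. We show that in every genus $g\ge 2$ the manifold given by a random Heegaard splitting has a co-oriented taut foliation, with probability tending to one. The same holds for random integral homology spheres, which therefore satisfy all three conditions of the L–space conjecture. The tool is a family of Dehn surgeries on the boundaries of pairs of pants, in which the number of exceptions is bounded by linking numbers alone.

## 1 Introduction

By [Ga], a closed, orientable, irreducible 3–manifold with positive first Betti number has a taut foliation. For rational homology spheres there is no such theorem, and infinitely many hyperbolic ones have no taut foliation [RSS]. In Dunfield's census [Du] about half have one and about half do not. The purpose of this paper is to decide which behavior is typical, in the random Heegaard splitting model of Dunfield and Thurston [DT].

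Our starting point is the list, by Rubinstein and Scharlemann [RS], of the ways in which a manifold can have two genus two splittings (see [BS] for a correction). Many of their examples come from Dehn surgery on curves in the splitting surface, sometimes three curves that cut it into pairs of pants, with much of the gluing left arbitrary. All these splittings have Hempel distance at most three [BS], so a random gluing avoids the list [Ma]. Here surgery on such triples of curves is used to study the typical manifold instead.

Some cases are already understood. In genus one only $S^1\times S^2$ has a taut foliation. In higher genus a random splitting gives a hyperbolic manifold [Ma], so reducible manifolds can be set aside. Gabai's theorem covers positive Betti number, but a random splitting gives a rational homology sphere [DT]. So rational homology spheres are the whole problem.

The main result is Theorem 7.1. Here are three of its consequences, each holding with probability tending to one as the length of the random gluing grows.

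- A random 3–manifold of any fixed Heegaard genus $g\ge2$ has a co-oriented taut foliation. So it is not an L–space, and it has a tight contact structure for each orientation.
- A random integral homology sphere has a co-oriented taut foliation and a left-orderable fundamental group, and is not an L–space. So it satisfies the L–space conjecture of [BGW], [Ju].
- A random 3–bridge link is not quasi-alternating.

Behind these is a statement with no randomness in it (Theorem 6.3). There is a finite list of elements of the Torelli group such that, for *every* Heegaard splitting of genus $g$, regluing by most members of the list gives a manifold with a tautly foliated summand.

The closest earlier constructions are those of Roberts [Ro], Li and Roberts [LR], and Kalelkar and Roberts [KaR]. They foliate Dehn fillings whose slopes are near the boundary slopes of a fiber or a minimal genus Seifert surface. In genus two, Li [Li] builds a taut foliation from a left order. For a random gluing we have neither a fibration nor an order, and we need estimates that do not depend on the manifold. These come from a parity argument: in the direction of a pair of pants, the Thurston norm always has slope $+1$ or $-1$. The use of commutators to alter holonomy is taken from [Ga]. Resampling one block of a random walk is also a known device, used for example in [Go].

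Several things are not settled here. We get no rate of convergence, and we prove left-orderability only for integral homology spheres. Nor do we decide the question left open in [RS], of which pairs on that list are non-isotopic.

Throughout, manifolds are compact and oriented unless they are covering spaces. Foliations are topological, co-oriented and of codimension one. A foliation is *taut* if every leaf meets a closed transversal. By [Ca] and [CKR] it can then be isotoped to have smooth leaves and to be taut in each of the usual senses.

A closed manifold *has a taut summand* if it is $M'\# Z$, where $M'$ has a taut foliation. We allow $M'=S^1\times S^2$. Since $S^3$ has no taut foliation [No], a prime manifold with a taut summand has a taut foliation itself.

## 2 Twisting along pairs of pants

Let $R_1,\dots,R_s$ be disjoint oriented pairs of pants imbedded in a rational homology sphere $M$. Let $\gamma_1,\dots,\gamma_{3s}$ be their oriented boundary curves, with $\gamma_i\subset\partial R_{j(i)}$. Let $X$ be the exterior of this link, and $T_i$ the boundary torus at $\gamma_i$. We also write $R_j$ for $R_j\cap X$.

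On $T_i$ there are the meridian $\mu_i$ and the longitude $\lambda_i=T_i\cap R_{j(i)}$. The meridians form a basis of $H_1(X;\mathbb Q)$.

**Definition 2.1** Suppose that the three longitudes of $R_j$ span a subspace of $H_1(X;\mathbb Q)$ that does not depend on $j$. A *weight* is then a class $\theta\in H^1(X;\mathbb Q)$ for which every $v_i=\theta(\lambda_i)$ is a non-zero integer. We put $m_i=\theta(\mu_i)$ and call $m=\max|m_i|$ the *size* of the weight.

The three numbers $v_i$ belonging to one pair of pants have sum zero.

Let $\rho_j\in H^1(X;\mathbb Z)$ be dual to $R_j$. It is $1$ on the three meridians of $\partial R_j$, and $0$ on the other meridians and on all longitudes. For $k\in\mathbb R^s$ put
$$\Theta_k=\theta+\sum_j k_j\rho_j .$$
If $k\in\mathbb Z^s$ and each $v_i$ divides $k_{j(i)}$, let $M_k$ be the Dehn filling of $X$ along the slopes
$$\sigma_i=\mu_i-\frac{k_{j(i)}}{v_i}\,\lambda_i .$$
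These slopes are chosen so that, for every such $k$,
$$\Theta_k(\lambda_i)=v_i,\qquad \Theta_k(\sigma_i)=m_i. \tag{1}$$
So a surface dual to a multiple of $\Theta_k$ fails to close up in $M_k$, but by an amount independent of $k$.

**Example 2.2** Let $X=R\times S^1$, with fiber $h$, and let $\mu_i=h+\lambda_i$. Take $\theta(h)=0$ and $v=(1,1,-2)$. Then $M_{-2N}$ is the Seifert manifold that double covers $S^3$ branched over the pretzel link $(2N+1,\,2N+1,\,1-N)$. For $N=0,1,2$ it is a lens space or a sum of lens spaces. So some values of $k$ will have to be excluded.

**Lemma 2.3** *Suppose that $I\subset\{1,\dots,3s\}$, and that some $\alpha\in H^1(X;\mathbb Q)$ has $\alpha(\lambda_i)=v_i$ for $i\in I$ and $\alpha(\lambda_i)=0$ for $i\notin I$. Then $I$ is empty or contains every index.*

**Proof** The longitudes of $R_j$ have sum zero in homology. No one or two of their three numbers $v_i$ have sum zero. So $I$ contains all or none of the indices of $R_j$. If it contains none for some $j$, then $\alpha$ vanishes on the common span of the longitudes, and $I$ is empty. ∎

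**Lemma 2.4** *We can write $X=X'\# Z$, with $Z$ closed and $X'$ irreducible, so that the longitudes bound disjoint pairs of pants in $X'$ as they do in $X$. The boundary of $X'$ is incompressible.*

**Proof** Every sphere in $X$ separates, since $M$ is a rational homology sphere. So it splits $\theta$ as a sum of two classes, one supported on each side. By Lemma 2.3 all of $\partial X$ lies on one side. The prime decomposition now gives $X=X'\#Z$.

An essential curve in $R_j$ is parallel to a longitude, so $\theta$ is non-zero on it and it bounds no disk in $X$. Hence a circle of intersection with $\bigcup R_j$ that is innermost on the summing sphere bounds a disk in $\bigcup R_j$. Exchanging disks repeatedly moves the pants off the sphere and does not change their boundaries.

Finally, an irreducible manifold with a compressible boundary torus is a solid torus, and $X'$ has at least three boundary components. ∎

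The weight restricts to a weight on $X'$ with the same $v_i$ and $m_i$. The corresponding filling of $X'$ is a summand of $M_k$. So in Sections 4 and 5 we assume that $X$ is irreducible and $\partial X$ is incompressible.

## 3 Staircases and holonomy—some technical lemmas

**Lemma 3.1** *Let $v_1,v_2,v_3$ be non-zero integers with sum zero, and let $R$ be a pair of pants with boundary $\lambda_1\cup\lambda_2\cup\lambda_3$. There is a map $\varphi\colon R\to\mathbb R/\mathbb Z$ with these properties.*

1. *It restricts to a covering of degree $v_i$ on $\lambda_i$.*
2. *Each rational point is a regular value, and its preimage consists of arcs.*
3. *For $\epsilon=\pm1$ and each $i$, the "staircase"*
$$\tilde R=\{(z,t)\in R\times\mathbb R\mid \varphi(z)+\epsilon t\equiv0 \bmod 1\}$$
*contains a once-punctured torus $Q$ that meets $\partial\tilde R$ in a single arc $\beta\subset\partial Q$, lying over $\lambda_i$.*

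**Proof** Regard $R$ as the Riemann sphere with small disks about $0,1,\infty$ removed. Put
$$\varphi(z)=c-\tfrac1{2\pi}\arg\big(z^{v_1}(z-1)^{v_2}\big).$$
This satisfies (1) and has one critical point. Choose $c$ to make the critical value irrational. A closed level curve cannot be inessential, since $\varphi$ is harmonic. It cannot be $\partial$–parallel, since $v_i\ne0$. This gives (2).

A component of $\tilde R$ is an infinite cyclic cover of $R$. The intermediate $d$–fold cover has Euler characteristic $-d$ and at most $\sum|v_i|$ boundary circles. So its genus tends to infinity with $d$. It can be cut along a number of arcs independent of $d$ to give a surface that lifts to $\tilde R$, and each cut lowers the genus by at most one.

So the component contains two simple closed curves that cross once. Join their union by an arc to a boundary line over $\lambda_i$, and let $Q$ be a regular neighborhood of the result. ∎

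Write $\beta'$ for the closure of $\partial Q-\beta$.

**Lemma 3.2** *Let $g$ be an increasing homeomorphism of a closed interval $J$. Then $Q\times J$ has a foliation transverse to the $J$ factor, tangent to $Q\times\partial J$, which is the product foliation over $\beta'$ and has holonomy $g$ along $\beta$. Every leaf meets $\beta\times J$.*

**Proof** The maps $g$ and $g^2$ have the same fixed set, and they move each complementary interval in the same direction. So they are conjugate, say $g^2=hgh^{-1}$, and $g=hgh^{-1}g^{-1}$ is a commutator.

Suspend a representation of the free group $\pi_1(Q)$ that sends $\partial Q$ to $g$. Trivialize the resulting $J$–bundle so that it is a foliated product over $\beta'$. Each leaf covers $Q$, so it meets $\beta\times J$. ∎

Fix a non-zero integer $v$. A homeomorphism of $\mathbb R$ is *periodic* if it is increasing and commutes with translation by $v$. Its *displacement* is $\sup|G(u)-u|$. For $l\in\mathbb Z$ let $J_l=[\,l/4,\ l/4+1/2\,]$.

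**Lemma 3.3** *For each $m\ge0$ there is a sequence of integers $l_1,\dots,l_r$, with $r\le4|v|(4m+5)$, that has the following property. Every periodic homeomorphism $G$ of displacement at most $m+1$ is a product $g_r\cdots g_1$, where $g_n$ is periodic and supported in $J_{l_n}+v\mathbb Z$.*

**Proof** Suppose first that the displacement is less than $1/4$. The points of $\frac12\mathbb Z$ are the midpoints of the intervals $J_l$ with $l$ odd. So there is a periodic $G'$ that preserves each of these intervals and agrees with $G$ on $\frac12\mathbb Z$. Then $G'^{-1}G$ preserves each $J_l$ with $l$ even. This writes $G$ as a product of $4|v|$ factors of the required kind, in an order independent of $G$.

In general put $n=\lfloor4m+5\rfloor$ and $G_t=(1-t)\,\mathrm{id}+tG$. Then $G$ is the product of the $n$ periodic homeomorphisms $G_{(a+1)/n}G_{a/n}^{-1}$. Each has displacement at most $(m+1)/n<1/4$. ∎

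## 4 The Thurston norm in the direction of a pair of pants

For a surface $S$, let $\chi_-(S)$ be the sum of $-\chi$ over the components with negative Euler characteristic. For $\alpha\in H^1(X;\mathbb Z)$, let $x(\alpha)$ be the least value of $\chi_-$ on a properly imbedded surface dual to $\alpha$.

By [Th], $x$ extends to a seminorm on $H^1(X;\mathbb R)$. It is the maximum of a finite set $E$ of linear functionals, each taking integer values on integral classes. Choose $E$ minimal. Then each $e\in E$ agrees with $x$ on some open cone.

**Definition 4.1** A properly imbedded oriented surface $S\subset X$ is *neat* if it has no closed components, its boundary on each $T_i$ is a possibly empty family of essential, coherently oriented curves, and $\chi_-(S)=x([S])$.

**Lemma 4.2** *Every integral class is dual to a neat surface. A neat surface $S$ is incompressible, and $-\chi(S)=x([S])$.*

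**Proof** Start with a surface that minimizes $\chi_-$. Cap off inessential boundary circles. No disk components remain, since $\partial X$ is incompressible. Next join adjacent, oppositely oriented boundary curves by annuli. Neither step raises $\chi_-$. A closed component misses the meridians, so its dual class is zero and it can be discarded.

A neat surface has no disk or sphere components, so $\chi_-=-\chi$. A compression could create neither a disk nor a sphere, so it would lower $\chi_-$. ∎

**Lemma 4.3** *For every $e\in E$ and every $j$ we have $e(\rho_j)=\pm1$.*

**Proof** For an integral class $\alpha$, let $p(\alpha)$ be the number of tori $T_i$ on which $\alpha$ is non-zero mod $2$. A neat surface dual to $\alpha$ has an odd number of boundary curves on exactly these tori. The Euler characteristic of an orientable surface has the parity of its number of boundary curves. So $x(\alpha)\equiv p(\alpha)\pmod 2$.

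Choose an integral class $\alpha$ in an open cone on which $e=x$. For large $n$ the class $\rho_j+2n\alpha$ lies in that cone. Hence
$$e(\rho_j)\equiv e(\rho_j+2n\alpha)=x(\rho_j+2n\alpha)\equiv p(\rho_j)=3\pmod 2 .$$
But $|e(\rho_j)|\le x(\rho_j)\le\chi_-(R_j)=1$. ∎

It follows that
$$x(\Theta_k)=\max_{\epsilon}\,(a_\epsilon+\epsilon\cdot k),$$
where $\epsilon$ runs over a subset of $\{\pm1\}^s$ and the $a_\epsilon$ are constants. We have no control over these constants, and will need none.

**Definition 4.4** A *wall* is a hyperplane in $\mathbb R^s$ on which two of the functions $a_\epsilon+\epsilon\cdot k$ agree. A point $k$ is *$D$–clear* if the cube $k+[-D,D]^s$ meets no wall.

There are at most $\binom{2^s}{2}$ walls. Each has an equation $\eta\cdot k=c$, with $\eta$ a non-zero vector whose entries are $0$ or $\pm1$.

If $k$ is $D$–clear, one of the functions is the maximum on the whole cube. So for some $\epsilon\in\{\pm1\}^s$,
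$$x(\Theta_k)=x(\Theta_{k-D\epsilon})+sD. \tag{2}$$

## 5 From a surface to a foliation

Fix a positive multiple $q$ of $4$ for which $q\theta$ is an integral class. It may be very large. None of the estimates will depend on it.

**Lemma 5.1** *Let $D$ be a positive integer and let $k\in\mathbb Z^s$ be $D$–clear. There are disjoint product neighborhoods $R_j\times[0,D]$ of the pants, and a map $f\colon X\to\mathbb R/q^{-1}\mathbb Z$ with periods $\Theta_k$, such that:*

1. *on $R_j\times[0,D]$ we have $f\equiv\varphi_j(z)+\epsilon_jt$, with $\epsilon_j=\pm1$ and $\varphi_j$ as in Lemma 3.1;*
2. *$S=f^{-1}(0)$ is neat, and $\partial S$ crosses each annulus $\lambda_i\times[0,D]$, and its complement in $T_i$, in spanning arcs;*
3. *$S\cup\partial X$ is connected.*

**Proof** Take $\epsilon$ as in equation (2). Let $S_0$ be a neat surface dual to $q\Theta_{k-D\epsilon}$. Isotope it to meet $\lambda_i$ in $q|v_i|$ points, all of one sign.

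The two ends of an arc of $S_0\cap R_j$ have opposite signs, so they lie on different boundary curves. A system of such arcs in a pair of pants is determined up to isotopy by its numbers of endpoints. Since all three numbers are positive, the arcs cut $R_j$ into disks. So any circle of $S_0\cap R_j$ is inessential in $R_j$. These circles can be removed by an isotopy, because $S_0$ is incompressible and $X$ is irreducible. We may therefore identify $R_j$ with the model of Lemma 3.1 so that $S_0\cap R_j=\varphi_j^{-1}(q^{-1}\mathbb Z)$, with matching co-orientations.

Choose a thin product neighborhood of $R_j$ in which $S_0$ is vertical. Parameterize it as $R_j\times[0,D]$, with $t$ increasing in the positive normal direction. There is a map $f_0\colon X\to\mathbb R/q^{-1}\mathbb Z$ with $f_0^{-1}(0)=S_0$ which equals $\varphi_j(z)$ on this neighborhood. Put $f=f_0+\epsilon_jt$ there, and $f=f_0$ elsewhere. This is continuous, since $D$ is an integer, and its periods are $\Theta_k$.

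The surface $S=f^{-1}(0)$ is the oriented double-curve sum of $S_0$ with $qD$ parallel copies of each $\epsilon_jR_j$. The sum is taken along arcs, so every component still meets $\partial X$. The curves $\partial S$ consist of spanning arcs as claimed, and they cross $\lambda_i$ always in one direction. So they are essential and coherently oriented, and $S$ has no disk components. By equation (2),
$$\chi_-(S)=-\chi(S)=q\,x(\Theta_{k-D\epsilon})+qsD=x(q\Theta_k).$$
So $S$ is neat.

Finally, let $S'$ be the part of $S$ in one component of $S\cup\partial X$. Lemma 2.3, applied to $q^{-1}$ times the class dual to $S'$, shows that this component contains every $T_i$. ∎

We use Gabai's theorem in the following form [Ga, 4.2, 5.1, 5.3]. Let $Y$ be a sutured manifold whose sutures are annuli, with a suture on every component. Suppose $Y$ is *taut*: it is irreducible, and its horizontal boundary is incompressible and minimizes $\chi_-$ in its homology class rel the sutures. Then $Y$ has a foliation with three properties.

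- It is tangent to the horizontal boundary and transverse to the sutures.
- On each suture it induces the suspension of an interval homeomorphism.
- Each leaf meets a closed transversal, or a transverse arc with both ends on the horizontal boundary.

We also use the fact that cutting along a product disk preserves tautness [Ga, 3.12].

**Theorem 5.2** *There is a constant $C$, depending only on the integers $v_i$, with the following property. Suppose that the weight has size $m$, that $D\ge C(1+m)$ is an integer, and that $k$ is a $D$–clear point for which $M_k$ is defined. Then $M_k$ has a taut summand. If $X$ is irreducible, $M_k$ has a taut foliation.*

**Proof** By Lemma 2.4 we may take $X$ irreducible. Let $f$ and $S$ be given by Lemma 5.1. The plan is to foliate $X$ with $S$ as a union of leaves, and then to correct the boundary slopes inside the staircases.

**Step 1: Choosing boxes.** Fix a torus $T_i$, and drop the subscript $j=j(i)$. Lift $f|T_i$ to a real function $\Psi$ on the universal cover of $T_i$. Choose one strip in that cover lying over $\lambda_i\times[0,D]$. After adding an element of $q^{-1}\mathbb Z$ to $\Psi$, we have $\Psi\equiv\varphi+\epsilon t\pmod 1$ on the strip.

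Let $Q\subset\tilde R$ be the punctured torus given by Lemma 3.1 for the index $i$. The vertical translates of $\tilde R$ by numbers in $[0,1)$ are disjoint. So for $t_0\in\frac14\mathbb Z$, the translates of $Q$ by $[t_0,t_0+\frac12]$ fill an imbedded product $Q\times J$. When it lies in $R\times(0,D)$ we call it a *box*. It meets $\partial X$ in the *window* $\beta\times J$. It meets $S$ in parallel copies of $Q$, which include its top and bottom because $4$ divides $q$.

The lifts of the window to the strip differ by multiples of $\lambda_i$. So $\Psi$ maps them onto the intervals of $J_l+v_i\mathbb Z$, for some $l$. Every residue of $l$ mod $4v_i$ occurs as $t_0$ runs through an interval of length $|v_i|$.

Let $l_1,\dots,l_r$ be the sequence given by Lemma 3.3 for $v_i$ and $m$. Choose boxes realizing $l_1,\dots,l_r$ in that order, in disjoint horizontal slabs of $R\times(0,D)$. Do this for all three boundary curves of every pair of pants, using disjoint slabs throughout. The height needed for one slab depends only on the $v_i$, and $r\le4|v_i|(4m+5)$. So there is room if $D\ge C(1+m)$, for a suitable $C$.

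**Step 2: Foliating outside the boxes.** Cut $X$ along $S$. The result is a sutured manifold $Y$, whose sutures are the annuli of $\partial X-\partial S$. It is irreducible, since $S$ is incompressible. A surface in $Y$ homologous rel the sutures to the horizontal boundary represents $2[S]$ in $X$. So $Y$ is taut, since $S$ is neat.

The surface $S$ divides each box into layers $Q\times I$. Each layer is cut off from $Y$ by the product disk $\beta'\times I$. Removing all layers leaves a taut sutured manifold $Y'$. Give it Gabai's foliation.

Each suture of $Y'$ meets the neighborhoods $R_j\times[0,D]$ in disjoint spanning rectangles. A suspension can be made a product on any such family of rectangles. So after an isotopy of $Y'$, the leaves in these rectangles are the level curves of $f$.

Now foliate each box as in Lemma 3.2, with holonomy still to be chosen. The pieces fit together to give a foliation $\mathcal F$ of $X$, transverse to $\partial X$.

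**Step 3: Closing the boundary leaves.** Return to the universal cover of $T_i$. Let $\ell$ be the bottom edge of the chosen strip, and let $\ell'$ be its translate by $\mu_i$. The function $\Psi$ is a coordinate on each of these lines. Every leaf runs from $\ell$ across the strip and then on to $\ell'$.

Within the strip, $\Psi$ is constant along a leaf except where the leaf crosses a window. Crossing the slab of the $n$th box therefore changes $\Psi$ by a periodic homeomorphism $g_n$ supported in $J_{l_n}+v_i\mathbb Z$. By Lemma 3.2 we can make $g_n$ any such homeomorphism. The choice has no effect on the other tori.

Between the strip and $\ell'$, a leaf stays between two consecutive lifts of $\partial S$. So there $\Psi$ changes by a periodic homeomorphism $H$ of displacement at most $1/q$. This map is independent of the $g_n$. The total holonomy from $\ell$ to $\ell'$ is $Hg_r\cdots g_1$.

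The map $u\mapsto H^{-1}(u+m_i)$ is periodic, with displacement at most $m+1$. By Lemma 3.3 we can choose the $g_n$ so that
$$Hg_r\cdots g_1(u)=u+m_i\quad\text{for all }u.$$
Translation by $\sigma_i$ carries $\ell$ to $\ell'$, and by equation (1) it raises $\Psi$ by exactly $m_i$. So every leaf of $\mathcal F|T_i$ is a closed curve of slope $\sigma_i$. Do this for each $i$, and extend $\mathcal F$ over $M_k$ by meridian disks.

**Step 4: Tautness.** For leaves $L,L'$, write $L\to L'$ if a positively transverse arc runs from $L$ to $L'$. This relation is transitive, and $L\to L$ exactly when $L$ meets a closed transversal.

The core of the $i$th filling torus is a closed transversal. So $L\to L'$ for any two leaves that meet $T_i$. Next take a component of $S$ and delete the copies of $Q$ that lie in boxes. What remains is connected, lies in one leaf, and meets the same tori as before. Since $S\cup\partial X$ is connected, $L\to L'$ for any two leaves that meet $\partial X$.

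These leaves include all that meet a box or meet $S$. Any other leaf lies in the interior of $Y'$. It meets a closed transversal, or a transverse arc with both ends on $S$. In the second case the arc can be closed up, by the previous paragraph. So $\mathcal F$ is taut. ∎

## 6 Twists in the Torelli group

Let $P$ be a closed surface of genus $g\ge2$. Let $M=A\cup_PB$ be a closed connected 3–manifold, with $\partial A=\partial B=P$. We do not need $A$ and $B$ to be handlebodies. For a mapping class $\psi$ of $P$, let $M_\psi$ be the result of cutting along $P$ and regluing by $\psi$.

Surgery with slope $\mu+n\lambda$ on a level curve $\gamma$ of a collar $P\times[0,1]$, where $\lambda$ is the surface framing, is the same as regluing by a power of the Dehn twist $\tau_\gamma$. We fix the sign convention so that this power is $n$.

Call $(a,b)$ a *primitive pair* if $a,b$ are members of a symplectic basis of $H_1(P;\mathbb Z)$ and $a\cdot b=0$. The mapping class group is transitive on primitive pairs. So for each we can fix a pair of pants $R(a,b)\subset P$ whose oriented boundary curves have classes $a$, $b$, $-a-b$.

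Given a primitive pair, put
$$R_1=R(a,b)\times\{\tfrac13\},\qquad R_2=R(a,a+b)\times\{\tfrac23\}.$$
The six boundary curves have classes
$$a,\quad b,\quad -a-b;\qquad a,\quad a+b,\quad -2a-b.$$
All six longitudes can be pushed within $X$ to the level $P\times\{\frac12\}$. So the two triples span the same subspace of $H_1(X;\mathbb Q)$.

When $M$ is a rational homology sphere, we look for a weight that is $1$ on both $a$ and $b$ at that level. Then
$$v=(1,1,-2;\ 1,2,-3). \tag{3}$$
For $k=(2N,-6N)$ the filling $M_k$ is $M_\psi$, where, composing in the order of the levels,
$$\psi=\psi(a,b,N)=\big(\tau_{\gamma_1}^{-2N}\tau_{\gamma_2}^{-2N}\tau_{\gamma_3}^{N}\big)\big(\tau_{\gamma_4}^{6N}\tau_{\gamma_5}^{3N}\tau_{\gamma_6}^{-2N}\big).$$
This mapping class is defined without reference to $A$, $B$ or the weight.

**Lemma 6.1** *Each $\psi(a,b,N)$ lies in the Torelli group. Given a weight satisfying (3), the point $(2N,-6N)$ is $D$–clear for all but at most $6(2D+1)$ integers $N$.*

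**Proof** The six classes span an isotropic subspace. So a product of twists $\tau_{\gamma_i}^{n_i}$ acts trivially on homology when $\sum n_i[\gamma_i]^2=0$ in the symmetric square of $H_1(P)$. Here
$$-2a^2-2b^2+(a+b)^2+6a^2+3(a+b)^2-2(2a+b)^2=0 .$$

There are at most six walls $\eta\cdot k=c$. Up to sign, $\eta\cdot(2N,-6N)$ is one of $2N$, $4N$, $6N$, $8N$. The cube about $k$ meets the wall only if $|\eta\cdot k-c|\le2D$. This holds for at most $2D+1$ integers $N$. ∎

It remains to bound the size of the weight independently of $M$.

**Lemma 6.2** *There is a number $d$, depending only on $g$, with the following property. For each $K$ there are primitive pairs $(a_1,b_1),\dots,(a_K,b_K)$ and a number $m_0$ such that, whenever $A\cup_PB$ is a rational homology sphere, all but at most $d$ of these pairs admit a weight of size at most $m_0$ satisfying (3).*

**Proof** Identify $H_1(P;\mathbb R)$ symplectically with $\mathbb C^g$. Let $\mathcal O$ be the set of linearly independent pairs $(y,z)$ with $y\cdot z=0$. It is a single orbit of $Sp(2g,\mathbb R)$. Let $V$ be the space of functions on $\mathcal O$ given by polynomials of degree at most four, and let $d=\dim V$.

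The group $Sp(2g,\mathbb Z)$ is Zariski dense in $Sp(2g,\mathbb R)$, which is an irreducible variety. So for any finitely many non-zero elements of $V$ there is a primitive pair at which none of them vanishes. We can therefore choose $K$ primitive pairs, one after another, so that the evaluations at any $d$ of them are linearly independent on $V$.

All norms on $V$ are equivalent. So there is $c>0$ such that, for each $F\in V$,
$$|F(a_l,b_l)|\ge c\,\|F\|\quad\text{for all but fewer than }d\text{ indices }l. \tag{4}$$
Here $\|F\|$ is the maximum of $|F|$ on the orthonormal pairs in $\mathcal O$.

Now let $M=A\cup_PB$ be a rational homology sphere. The kernels $L_A,L_B$ of the maps from $H_1(P;\mathbb R)$ to the homology of $A$ and of $B$ are complementary Lagrangians. Write $y=y_A+y_B$ accordingly. The linking number of $y\times\{\frac13\}$ with $z\times\{\frac12\}$ is $y_B\cdot z_A$, up to a fixed sign. Let $\Lambda$ be the symmetric part of this linking form. The skew part is a multiple of the intersection form, so on an isotropic plane the linking form equals $\Lambda$.

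After a unitary change of coordinates, $L_A=\mathbb R^g$ and $L_B=\{Ww+iw\mid w\in\mathbb R^g\}$, with $W$ real and diagonal. Then $\Lambda$ is an orthogonal sum over the $g$ coordinate complex lines. On the $n$th line its quadratic form is $\pm w(u-W_{nn}w)$ at $u+iw$, which has determinant $-\frac14$.

So every line contains a unit vector on which the quadratic form has absolute value at least $\frac12$. One line contains a unit vector on which it has absolute value $\|\Lambda\|$, the operator norm. Since $g\ge2$, we can take two such vectors from different lines. They form an orthonormal pair in $\mathcal O$. Hence the Gram determinant
$$F(y,z)=\Lambda(y,y)\Lambda(z,z)-\Lambda(y,z)^2$$
satisfies $\|F\|\ge\frac12\|\Lambda\|$.

Let $l$ be an index for which (4) holds. The Gram matrix of $(a_l,b_l)$ has determinant at least $\frac c2\|\Lambda\|$ in absolute value. Its entries are at most $c'\|\Lambda\|$, where $c'$ depends only on the chosen pairs. So the entries of its inverse are at most $2c'/c$. The equations
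$$\Lambda(m_1a_l+m_2b_l,\,a_l)=\Lambda(m_1a_l+m_2b_l,\,b_l)=1$$
therefore have a rational solution with $|m_1|,|m_2|\le m_0=4c'/c$.

Let $\theta$ be linking number with $m_1\gamma_1+m_2\gamma_2$. It satisfies (3), and its values on the meridians are $m_1,m_2,0,0,0,0$. ∎

**Theorem 6.3** *For each $g\ge2$ and $\delta>0$ there is a finite list $\psi_1,\dots,\psi_n$ of elements of the Torelli group of $P$ with the following property. For every closed 3–manifold $M=A\cup_PB$, at least $(1-\delta)n$ of the manifolds $M_{\psi_1},\dots,M_{\psi_n}$ have a taut summand.*

**Proof** Choose $K>2d/\delta$, and take the pairs and the number $m_0$ of Lemma 6.2. Let $C$ be the constant of Theorem 5.2 for the integers (3). Choose integers $D\ge C(1+m_0)$ and $K'>12(2D+1)/\delta$. The list is
$$\psi(a_l,b_l,N),\qquad 1\le l\le K,\quad 1\le N\le K'.$$

Regluing by an element of the Torelli group does not change homology. So if $b_1(M)>0$, every $M_\psi$ has a prime summand with positive Betti number. That summand has a taut foliation by [Ga, 5.5], or is $S^1\times S^2$.

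If $M$ is a rational homology sphere, Lemmas 6.1 and 6.2 and Theorem 5.2 apply. The proportion of exceptions is at most
$$\frac dK+\frac{6(2D+1)}{K'}<\delta. \qquad ∎$$

## 7 Random Heegaard splittings

Let $\nu$ be a probability measure on the mapping class group of $P$, and let $w_n$ be the product of $n$ independent samples from $\nu$.

**Theorem 7.1** *Let $g\ge2$, and suppose that the semigroup generated by the support of $\nu$ contains the Torelli group. Then the probability that $M_{w_n}$ has a taut summand tends to $1$ as $n\to\infty$. The convergence is uniform over all closed manifolds $M=A\cup_PB$.*

**Proof** The identity lies in the semigroup, so $\nu^{*p}(1)>0$ for some $p\ge1$. Given $\delta>0$, take the list of Theorem 6.3. Each member has positive mass under some convolution power of $\nu$, and the exponent can be raised by any multiple of $p$. So there are an exponent $r$ and a sublist, containing at least $1/p$ of the list, all of whose members have positive mass under $\nu^{*r}$.

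Let $\nu_0$ be the law of a uniformly chosen member of the sublist. For every $A'\cup_PB'$, regluing by a sample from $\nu_0$ fails to give a taut summand with probability at most $p\delta$. We can write
$$\nu^{*r}=\kappa\,\nu_0+(1-\kappa)\,\nu_1,$$
with $\kappa>0$ and $\nu_1$ a probability measure.

Divide the walk into $\lfloor n/r\rfloor$ blocks of length $r$ and a remainder. Generate each block by first choosing $\nu_0$ or $\nu_1$, with probabilities $\kappa$ and $1-\kappa$, and then sampling from the chosen measure.

Suppose some block uses $\nu_0$, and condition on everything except the sample $\psi$ in the first such block. Then $w_n=u\psi u'$, with $u,u'$ fixed and $\psi$ distributed by $\nu_0$. Absorb $u$ and $u'$ into the identifications of $P$ with the boundaries of $A$ and $B$. The conditional probability that there is no taut summand is then at most $p\delta$.

So the total probability of failure is at most $p\delta+(1-\kappa)^{\lfloor n/r\rfloor}$. Let $n\to\infty$, and then let $\delta\to0$. ∎

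For the next two corollaries, $M=A\cup_PB$ is the genus $g$ Heegaard splitting of $S^3$, with $g\ge2$. We use the following case of Maher's theorem [Ma] (see also [LMW]). If $\nu$ has finite support which generates, as a semigroup, a subgroup containing the Torelli group, then $M_{w_n}$ is hyperbolic with probability tending to $1$.

**Corollary 7.2** *Suppose that $\nu$ has finite support which generates the mapping class group as a semigroup. With probability tending to $1$, the manifold $M_{w_n}$ has a co-oriented taut foliation, is not an L–space, and has a tight contact structure for each orientation.*

**Proof** A hyperbolic manifold is prime, so Theorem 7.1 gives the foliation. By [Bo] and [KR] it is approximated by positive and by negative weakly semi-fillable contact structures. These are tight, and by [OS1] the manifold is not an L–space. ∎

**Corollary 7.3** *Suppose that the support of $\nu$ generates the Torelli group as a semigroup, and is finite if $g\ge3$. With probability tending to $1$, the integral homology sphere $M_{w_n}$ has a co-oriented taut foliation and a left-orderable fundamental group, and is not an L–space.*

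**Proof** For $g\ge3$ the manifold is prime with probability tending to $1$, by Maher's theorem. For $g=2$ it is always prime, because Heegaard genus is additive and the only homology sphere of genus at most one is $S^3$. So Theorem 7.1 gives the foliation, and as before the manifold is not an L–space. An integral homology sphere with a co-oriented taut foliation has a left-orderable fundamental group [CD], [BB]. ∎

**Corollary 7.4** *Take a random walk on the six-strand braid group whose steps generate it as a semigroup. The probability that the plat closure is quasi-alternating tends to $0$.*

**Proof** The braid group maps onto the genus two mapping class group. The double branched cover of the plat closure is obtained by regluing a fixed genus two splitting by the image of the braid [BH]. So Theorem 7.1 applies. The double branched cover of a quasi-alternating link is an L–space [OS2]. Its summands are then L–spaces too, and none of them has a taut foliation. ∎
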